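\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand\C{\mathbb C}
\newcommand\GL{\mathbf{GL}}
\newcommand\fr{\mathfrak}
\newcommand\mc{\mathcal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{The discrete spectrum of tempered $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
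\subjclass[2020]{Primary 22E50; Secondary 22E35}
\keywords{$p$-adic symmetric space, relative discrete series, closed orbit, Plancherel density}

\begin{abstract}
We determine the relative discrete series of every tempered $p$-adic symmetric space, with multiplicities, in terms of distinguished discrete series of $\theta$-elliptic Levi subgroups. This covers all Galois pairs, and the linear and twisted linear periods on all inner forms of $\mathbf{GL}_{2n}$. The construction of these representations is valid for every symmetric space and allows non-tempered inducing data. An example shows that it is not exhaustive in general when the space is not tempered.
\end{abstract}
\maketitle

\section{Introduction}

Fix a finite extension $F$ of $\mathbb Q_p$, a connected reductive $F$-group $G$, and an $F$-involution $\theta$ of $G$ with group of fixed points $H$. The irreducible subrepresentations of $L^2(Z_GH\backslash G)$, taken with a unitary central character, are the relative discrete series (RDS) of $H\backslash G$. They are the unknown input in the Plancherel formulas of Sakellaridis--Venkatesh \cite{SV} and Delorme \cite{De}. In this paper we classify them whenever $L^2(H\backslash G)$ is tempered.

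Kato and Takano \cite{KT10} proved that distinguished discrete series of $G$ are RDS. Following Murnaghan's work on relatively supercuspidal representations, Smith obtained further RDS by induction from $\theta$-elliptic Levi subgroups. He considered the two spaces
\[
\GL_n(F)\times\GL_n(F)\backslash\GL_{2n}(F)\qquad\text{and}\qquad\GL_n(F)\backslash\GL_n(E),
\]
where $E/F$ is quadratic, and showed that $\tau_1\times\dots\times\tau_k$ is a RDS if the $\tau_i$ are pairwise inequivalent distinguished discrete series, at most one of odd degree \cite[Theorem 6.3]{Sm1}. The discrete spectra of these two spaces are now known from the Plancherel formulas of Duhamel \cite{Du} and Beuzart-Plessis \cite{BP1}. Likewise, for unitary and symplectic periods on $\GL_n$, Smith constructed RDS \cite{Sm2,Sm3}, and Plancherel formulas were found by Beuzart-Plessis \cite{BP2} and Lapid--Offen \cite{LO}. Gan and Gomez \cite{GG} treated several spaces of low rank by the theta correspondence. All of these works use special features of the space in question. For general $(G,\theta)$, Smith \cite{Sm4} has given a necessary condition for an induced form to be relatively supercuspidal.

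Our results need a few definitions. We call $H\backslash G$ \emph{tempered} if it satisfies the inequality of Benoist and Kobayashi \cite{BK} recalled in Definition \ref{def-temp}. This holds whenever $L^2(H\backslash G)$ is a tempered representation. Write $\Hom^{(2)}_H(\pi,1)$ for the space of $H$-invariant forms on $\pi$ whose relative matrix coefficients are square integrable modulo $Z_GH$. For irreducible $\pi$, its dimension is the multiplicity of $\pi$ in the discrete spectrum.

Let $Q=LU$ be a parabolic subgroup and $\sigma$ a representation of $L$. A double coset $QxH$ is \emph{elliptic} if $Q^x=x^{-1}Qx$ has a $\theta$-elliptic Levi factor. Such double cosets are closed, and integration over them gives a space of invariant forms
\[
\mc E(Q,\sigma)\subset\Hom_H(\iota_Q^G\sigma,1),\qquad
\mc E(Q,\sigma)\cong\bigoplus_{QxH\ \text{elliptic}}\Hom_{Q^x\cap H}\bigl(\sigma^x,\delta_{Q^x\cap H}\delta_{Q^x}^{-1/2}\bigr).
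\]
Finally, let $\mu^G$ be Harish-Chandra's $\mu$-function. The main result is the following.

\begin{thm*}[Theorem \ref{thm-class}]
Suppose that $H\backslash G$ is tempered. Then every RDS is a summand of $\iota_Q^G\tau$ for some parabolic subgroup $Q=LU$ and some discrete series $\tau$ of $L$. For every such pair $(Q,\tau)$,
\[
\Hom^{(2)}_H(\iota_Q^G\tau,1)=\begin{cases}\mc E(Q,\tau)&\text{if }\mu^G(\tau)\neq0,\\ 0&\text{if }\mu^G(\tau)=0.\end{cases}
\]
\end{thm*}

Thus Smith's regularity hypothesis is replaced by the weaker condition $\mu^G(\tau)\ne0$, which is also necessary. The representation $\iota_Q^G\tau$ may be reducible, multiplicity one is not assumed, and $p$ is arbitrary. The theorem applies to $\mathbf H(F)\backslash\mathbf H(E)$ for every connected reductive group $\mathbf H$ (Corollary \ref{cor-gal}), and to linear, twisted linear and Galois periods on all inner forms of general linear groups (Corollary \ref{cor-gl}).

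The existence half holds without any hypothesis on the space. In the next statement $L_\nu$ is the centralizer of $\nu$, and $\tau_\nu$ is the unramified twist of $\tau$ with real exponent $\nu$.

\begin{thm*}[Theorem \ref{thm-constr}]
Let $H\backslash G$ be any $p$-adic symmetric space. If $\tau$ is a discrete series of $L$, the exponent $\nu$ is dominant, and $\mu^{L_\nu}(\tau)\neq0$, then every form in $\mc E(Q,\tau_\nu)$ is square integrable.
\end{thm*}

This is a $p$-adic counterpart of Flensted-Jensen's construction \cite{Fl}. The theorem of Oshima and Matsuki \cite{OM} for real groups suggests that it might give all RDS of all symmetric spaces. That is false, already for a hyperboloid of $\mathbf{SO}_5$ (Proposition \ref{prop-counter}). So temperedness cannot be removed from the first theorem.

\begin{rmk}
The distinguished discrete series of Levi subgroups are the input to our classification, and we do not determine them. Nor do we classify the RDS of non-tempered spaces.
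\end{rmk}

For exhaustion we show that the support of an invariant form forces a lower bound on its coefficients; the idea of relating support to growth goes back to \cite{OM}. For existence, Smith shows that the unitary parts of certain Jacquet modules are not distinguished. We show instead that all the non-decaying waves in the asymptotics of a closed orbit form travel in directions lying in one open half-space. A conservation law then forces them to vanish. This is modelled on Rellich's uniqueness theorem and on positive commutator arguments in scattering theory, and is akin to the Maass--Selberg relations.

Sections \ref{sec-not}--\ref{sec-rep} contain notation and preliminaries. The main theorems are in Section \ref{sec-main} and the examples in Section \ref{sec-ex}. The two propositions on which the theorems rest are proved in Sections \ref{sec-supp} and \ref{sec-sq}.

\section{Notation and conventions}\label{sec-not}

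Let $\varpi$ be a uniformizer of $F$ and $q$ the order of the residue field. Algebraic groups and their morphisms are defined over $F$, and groups are identified with their $F$-points. Lie algebras are denoted by Gothic letters, and $\delta_B=|\det\Ad_{\fr b}|$ for an algebraic group $B$. Let $\fr g=\fr h\oplus\fr s$ be the eigenspace decomposition of $\theta$, and put $X=Z_GH\backslash G$. Parabolic induction $\iota_Q^G$ and Jacquet modules are normalized. Discrete series are irreducible and unitary.

Unless stated otherwise, cocharacters take values in the derived group of $G$. A cocharacter $y$ defines a grading $\fr g=\bigoplus_j\fr g^y_j$ and a parabolic subgroup $P(y)$ with Lie algebra $\bigoplus_{j\geq0}\fr g_j^y$. We take the centralizer of $y$ as its Levi factor. A bar denotes the opposite parabolic subgroup or unipotent radical.

For a Levi subgroup $L$, let $A_L$ be its split centre, $\fr a_L$ the real span of the cocharacters of $A_L$, and $W(L)=N_G(L)/L$. The Killing form $\ip{\cdot}{\cdot}$ identifies $\fr a_L$ with the real span of the rational characters of $L/Z_G$. An element $s\in\fr a_L\otimes\C$ defines an unramified character $\chi_s$ of $L/Z_G$, with $\chi_s(y(\varpi))=q^{-\ip sy}$. Put $\tau_s=\tau\otimes\chi_s$. Given $Q=LU$, we call $s\in\fr a_L$ dominant (strictly dominant) if $\ip\beta s\ge0$ (respectively $>0$) for all roots $\beta$ of $A_L$ in $U$.

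A compact open subgroup is \emph{adapted} to a split torus $A$ if it is of the form $K=\exp(\varpi^m\fr k)$. Here $\fr k\subset\fr g$ is a lattice graded by the weights of $A$, which is $\theta$-stable if $A$ is, and $m$ is large. Such a $K$ has an Iwahori factorization with respect to $P(y)$ for each cocharacter $y$ of $A$. We write $e_K$ for the normalized Haar measure of $K$.

\section{Parabolic subgroups and tempered symmetric spaces}\label{sec-sym}

\subsection{Elliptic double cosets}
Let $Q$ be a parabolic subgroup. By \cite{HW}, $Q$ contains a $\theta$-stable maximal split torus, and $Q\backslash G/H$ is finite. The double cosets are locally closed.

\begin{defn}
A $\theta$-stable Levi subgroup $L$ is \emph{$\theta$-elliptic} if $\theta$ acts trivially on $\fr a_L$.
\end{defn}

By \cite[\S3.2]{Sm1}, this agrees with the notion used by Murnaghan and Smith. If $Q$ has a $\theta$-elliptic Levi factor, then $Q=P(y)$ with $\theta y=y$. Hence $Q$ is $\theta$-stable, $Q\cap H$ is cocompact in $H$, and $QH$ is closed. For $Q=LU$, we always represent an elliptic double coset by an $x$ such that $x^{-1}Lx$ is $\theta$-elliptic.

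\subsection{Tempered spaces}
For a $\theta$-fixed cocharacter $y$, put
\[
\Delta(y)=\sum_{j>0}j\,\tr(\theta\,|\,\fr g_j^y)=\sum_{j>0}j\,(\dim\fr h^y_j-\dim\fr s_j^y).
\]

\begin{defn}\label{def-temp}
The space $H\backslash G$ is \emph{tempered} if $\Delta(y)\le0$ for all $\theta$-fixed cocharacters $y$.
\end{defn}

For real groups this is the criterion of \cite{BK}. Closely related $p$-adic conditions appear in \cite{GO}. The next lemma justifies the terminology.

\begin{lem}
If $L^2(H\backslash G)$ is a tempered representation, then $H\backslash G$ is tempered.
\end{lem}

\begin{proof}
Let $a=y(\varpi)\in H$. Near the base point, $a$ acts linearly in the chart $\exp:\fr s\to H\backslash G$. So the diagonal matrix coefficient of the characteristic function of a small neighbourhood is $\gg q^{-n\sum_{j>0}j\dim\fr s^y_j}$ at $a^n$. By \cite[Theorem 2]{CHH} and \cite[Lemme II.1.1]{Wa}, it is $\ll n^d\delta_{P(y)}(a)^{n/2}$ for some $d$. Compare the exponents.
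\end{proof}

\subsection{The Cartan decomposition}
A \emph{chamber} is a pair $(S,P_0)$, where $S$ is maximal among the split tori on which $\theta$ acts by inversion, and $P_0=M_0N_0$ equals $P(z)$ for a generic cocharacter $z$ of $S$. Then $\theta P_0=\bar P_0$. Let $S^-$ be the finitely generated monoid of elements $z(\varpi)$, where $z$ is a $P_0$-dominant cocharacter of $S$. Put $\|z(\varpi)\|=\|z\|$. By \cite{BO}, there are finitely many chambers and a compact set $\Omega$ such that
\begin{equation}\label{eq-cartan}
G=\bigcup_{(S,P_0)}Z_GHS^-\Omega .
\end{equation}

\begin{lem}[cf.\ \cite{KT10,La}]\label{lem-vol}
If $K$ is adapted to $S$, then $K\subset H(K\cap\bar P_0)$. For any compact open subgroup $K$, the image of $a\omega K$ in $X$ has volume $\asymp\delta_{P_0}(a)^{-1}$, uniformly in $a\in S^-$ and $\omega$ in a compact set.
\end{lem}

\begin{proof}
Writing $Y=(Y+\theta Y)-\theta Y$ for $Y\in\fr n_0$ gives $\fr k=\fr k\cap\fr h+\fr k\cap\bar{\fr p}_0$. The first claim follows by successive approximation. For the second, we may take $K$ adapted and $\omega=1$. By the first claim,
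\[
HaKa^{-1}=H(K\cap M_0)\,a(K\cap\bar N_0)a^{-1}.
\]
This set lies over the open orbit $Z_G(M_0\cap H)\backslash\bar P_0$ of $X$, where its volume is a constant times $\delta_{P_0}(a)^{-1}$.
\end{proof}

\section{Induced representations and invariant linear forms}\label{sec-rep}

\subsection{Closed orbit forms}
Let $\sigma$ be a smooth representation of $L$, inflated to $Q=LU$, and put $\sigma^x(g)=\sigma(xgx^{-1})$. View the vectors of $\iota_Q^G\sigma$ as sections over $Q\backslash G$. By \cite[2.29]{BZ76}, the $H$-invariant forms on the compactly supported sections over $Q\backslash QxH$ are exactly
\begin{equation}\label{eq-form}
f\mapsto\int_{Q^x\cap H\backslash H}\ell(f(xh))\,dh,\qquad
\ell\in\Hom_{Q^x\cap H}\bigl(\sigma^x,\delta_{Q^x\cap H}\delta_{Q^x}^{-1/2}\bigr).
\end{equation}
If $QxH$ is closed, this is a form on $\iota_Q^G\sigma$. We define $\mc E(Q,\sigma)$ to be the span of these forms for the elliptic double cosets. It is the space of all invariant forms supported on the union of those double cosets.

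Suppose that $L$ is $\theta$-elliptic, $x=1$, and $\sigma=\tau_\nu$ with $\tau$ a discrete series and $\nu\in\fr a_L$. If $\ell\neq0$, its equivariance under $y(\varpi)$ gives
\begin{equation}\label{eq-nu}
2\ip\nu y=\Delta(y)\qquad\text{for all strictly dominant cocharacters $y$ of $A_L$.}
\end{equation}
In particular, $\nu$ is rational.

\subsection{Intertwining operators}
Let $\tau$ be a discrete series of $L$, with stabilizer $W(\tau)$ in $W(L)$, and put $\pi_s=\iota_Q^G\tau_s$. We realize all the $\pi_s$ on one space $V$ by restriction to a special maximal compact subgroup $K_0$ in good position relative to $L$. Integration over $K_0$ gives an inner product $(\cdot,\cdot)$ on $V$, which pairs $\pi_s$ invariantly with $\pi_{-\bar s}$. We use the following results of Harish-Chandra, Silberger and Langlands; see \cite[III.4, IV, V.2]{Wa}, \cite{Si1}, \cite[\S2]{Ar} and \cite{Si2}.

\smallskip
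(H1) For $Q'$ with Levi factor $L$, the standard operator $J_{Q'|Q}(s):\pi_s\to\iota_{Q'}^G\tau_s$ is a product of rank one operators, indexed by reduced roots $\beta$ in $U$. The factor for $\beta$ is holomorphic where $\ip{\operatorname{Re}s}\beta>0$. The function $\mu^G(\tau_s)=(J_{Q|\bar Q}(s)J_{\bar Q|Q}(s))^{-1}$ is the product of its rank one analogues $\mu_\beta(\tau_s)$, which are holomorphic at $s=0$. For imaginary $s$, the factor for $\beta$ is $\mu_\beta^{-1/2}$ times a unitary operator. So it is holomorphic along $\ip s\beta=0$ if $\mu_\beta(\tau)\ne0$.

\smallskip
(H2) The operators $J_{Q'|Q}(s)$ have normalizations that are holomorphic and unitary at $s=0$. For $w\in W(\tau)$ these give operators $\mc R_w(s):\pi_s\to\pi_{ws}$, and $w\mapsto\mc R_w=\mc R_w(0)$ is a projective unitary representation with $\mc R_1=1$. If $\mu^G(\tau)\neq0$, the $\mc R_w$ form a basis of $\End_G(\pi_0)$. If $\mu^G(\tau)=0$, then $\mc R_w$ is scalar for some reflection $w\in W(\tau)$.

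\smallskip
(H3) Every irreducible representation with unitary central character is a quotient of some $\pi_\nu$ with $\nu$ dominant, and it determines $(L,\tau,\nu)$ up to conjugacy. Let $Q_\nu\supset Q$ have Levi factor $L_\nu$, and write
\[
\rho=\iota_{Q\cap L_\nu}^{L_\nu}\tau=\bigoplus_i\rho_i\otimes\C^{n_i}
\]
with the $\rho_i$ irreducible and inequivalent. Each $I_i=\iota_{Q_\nu}^G(\rho_i\otimes\chi_\nu)$ has a unique irreducible quotient, and these quotients are inequivalent.

\smallskip
By (H1), all the $J_{Q'|Q}(s)$ are holomorphic at $s=\nu$ under the condition
\begin{equation}\label{eq-good}
\nu\text{ is dominant and }\mu^{L_\nu}(\tau)\neq0 .
\end{equation}

\subsection{Jacquet modules}
Let $z$ be a cocharacter, $P=P(z)=MN$ and $b=z(\varpi)$. In this subsection $z$ need not take values in the derived group. Represent each double coset $Q\gamma P$ by a $\gamma$ such that $z_\gamma=\gamma z\gamma^{-1}$ is a cocharacter of $L$. Call $\gamma$ \emph{central} if $z_\gamma$ is central in $L$.

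Fix $\nu\in\fr a_L$. For a closed $P$-stable set $\mc C\subset Q\backslash G$, let $V[\mc C]$ be the $P$-module of restrictions to $\mc C$ of sections in $\pi_\nu$. The Geometric Lemma \cite{BZ77} filters $V[\mc C]_N$ with one quotient $\sigma_\gamma$ for each $\gamma$ in $\mc C$.

Let $\gamma$ be central, and write ${}^\gamma M=\gamma M\gamma^{-1}$. Then $\sigma_\gamma$ is the conjugate of $\iota_{Q\cap{}^\gamma M}^{{}^\gamma M}\tau_\nu$, and $b$ acts on it by a scalar. Let $J_\gamma(s)$ be $J_{Q'|Q}(s)$ for $Q'=(Q\cap{}^\gamma M)\,{}^\gamma N$, followed by left translation by $\gamma$. Under \eqref{eq-good} we obtain maps
\[
J_\gamma(\nu):\pi_\nu\to\iota_P^G\sigma_\gamma,\qquad j_\gamma:V_N\to\sigma_\gamma,\quad j_\gamma(v)=(J_\gamma(\nu)v)(1).
\]

\begin{lem}\label{lem-geom}
\begin{enumerate}
\item The eigenvalues of $b$ on $\sigma_\gamma$ have modulus $q^{-\ip\nu{z_\gamma}}$ if $\gamma$ is central, and smaller modulus otherwise.
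\item Assume \eqref{eq-good}, and let $r>0$. Suppose that all $\gamma$ in $\mc C$ which contribute an eigenvalue of modulus $r$ are central. Then the corresponding $j_\gamma$ map the sum of the generalized eigenspaces of modulus $r$ in $V[\mc C]_N$ isomorphically onto $\bigoplus\sigma_\gamma$. In particular, $b$ is semisimple there.
\end{enumerate}
\end{lem}

\begin{proof}
The eigenvalues in (1) are those of $z_\gamma(\varpi)$ on the Jacquet module of $\tau_\nu$ along $L\cap P(z_\gamma)$. So (1) is Casselman's criterion \cite[Theorem 6.5.1]{Ca}.

For very dominant $s$, the value $(J_\gamma(s)v)(1)$ is given by integrals over subsets of $Q\gamma P$. By analytic continuation, $j_\gamma$ kills the sections that vanish on the closure of $Q\gamma P$. On sections that vanish on its boundary the integrals have compact support, and $j_\gamma$ is the map onto $\sigma_\gamma$ of the Geometric Lemma. Thus the map in (2) is triangular, with isomorphisms on the diagonal.
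\end{proof}

\subsection{Constant terms}\label{sec-ct}
We recall a construction of Kato--Takano \cite{KT08} and Lagier \cite{La}. Let $\lambda$ be an $H$-invariant form on an admissible representation $(\pi,V)$, let $(S,P_0)$ be a chamber, and let $K$ be adapted to $S$. The operators $T_a=\delta_{P_0}(a)^{-1/2}\pi(e_Kae_K)$ on $V^K$, for $a\in S^-$, satisfy $T_aT_{a'}=T_{aa'}$. Lemma \ref{lem-vol} gives $\lambda(\pi(ka)v)=\lambda(\pi(a)v)$ for $k\in K$ and $v\in V^K$. Hence
\begin{equation}\label{eq-Ta}
\lambda(\pi(a)v)=\delta_{P_0}(a)^{1/2}\lambda(T_av).
\end{equation}
Let $b=z(\varpi)\in S^-$ and $P=P(z)=MN$. For large $n$, the sequence $\delta_P(b)^{-n/2}\lambda(\pi(b^n)v)$ is therefore an exponential polynomial in $n$. Since $b$ contracts $N$, this exponential polynomial depends only on the image $\bar v$ of $v$ in $V_N$. Its value at $n=0$ defines a linear form $r_P\lambda$ on $V_N$, and
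\begin{equation}\label{eq-ct}
\lambda(\pi(b^n)v)=\delta_P(b)^{n/2}\,r_P\lambda(\pi_N(b)^n\bar v)\qquad\text{for large }n.
\end{equation}

\section{Classification of relative discrete series: The main theorems}\label{sec-main}

\begin{thm}\label{thm-constr}
Let $H\backslash G$ be any $p$-adic symmetric space, $Q=LU$ a parabolic subgroup, and $\tau$ a discrete series of $L$. If $\nu\in\fr a_L$ is dominant and $\mu^{L_\nu}(\tau)\ne0$, then
\[
\mc E(Q,\tau_\nu)\subset\Hom^{(2)}_H(\iota_Q^G\tau_\nu,1).
\]
In particular, if $\mc E(Q,\tau_\nu)\neq0$, then some irreducible quotient of $\iota_Q^G\tau_\nu$ is a RDS.
\end{thm}

\begin{proof}
It suffices to treat one elliptic double coset. After conjugating $(Q,L,\tau,\nu)$, we may assume that it is $QH$ and that $L$ is $\theta$-elliptic. This case is Proposition \ref{prop-sq}. For the last claim, the image of $\iota_Q^G\tau_\nu$ in the square integrable functions is unitary, hence semisimple.
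\end{proof}

\begin{thm}\label{thm-class}
Suppose that $H\backslash G$ is tempered. Then every RDS is a summand of some $\iota_Q^G\tau$, with $Q=LU$ parabolic and $\tau$ a discrete series of $L$. For every such pair, $\Hom_H^{(2)}(\iota_Q^G\tau,1)$ equals $\mc E(Q,\tau)$ if $\mu^G(\tau)\neq0$, and is zero if $\mu^G(\tau)=0$.
\end{thm}

\begin{proof}
Proposition \ref{prop-supp} shows that $\Hom_H^{(2)}(\pi_\nu,1)\subset\mc E(Q,\tau_\nu)$ for all dominant $\nu$. By (H3), a RDS is a quotient of such a $\pi_\nu$, so $\mc E(Q,\tau_\nu)\ne0$. Then \eqref{eq-nu} and temperedness give $\ip\nu y\le0$ for all strictly dominant $y$. Hence $\nu=0$, which proves the first claim. If $\mu^G(\tau)\neq0$, the same inclusion and Theorem \ref{thm-constr} give the stated equality.

Suppose that $\mu^G(\tau)=0$. By (H2), there are $w\in W(\tau)$ and $0\ne s\in\fr a_L$ such that $ws=-s$ and, after scaling, $\mc R_w(\zeta s)=1+\zeta\dot{\mc R}+O(\zeta^2)$. Let $\dot\pi(g)$ be the derivative of $\pi_{\zeta s}(g)$ at $\zeta=0$. Differentiating $\mc R_w(\zeta s)\pi_{\zeta s}(g)=\pi_{-\zeta s}(g)\mc R_w(\zeta s)$ gives
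\begin{equation}\label{eq-inner}
2\dot\pi(g)=\pi_0(g)\dot{\mc R}-\dot{\mc R}\pi_0(g).
\end{equation}
Let $\sigma$ be the family $\tau_{\zeta s}$ taken modulo $\zeta^2$. It is a self-extension of $\tau$ on which $Z_G$ acts by a character, and $\iota_Q^G\sigma$ has space $V\oplus\zeta V$. By \eqref{eq-inner}, the map $\pr(v_0+\zeta v_1)=v_1+\frac12\dot{\mc R}v_0$ is a $G$-map from $\iota_Q^G\sigma$ to $\pi_0$.

Let $\lambda\in\Hom^{(2)}_H(\pi_0,1)$. Then $\lambda\circ\pr$ is square integrable, so it lies in $\mc E(Q,\sigma)$ by Proposition \ref{prop-supp}. Choose a cocharacter $y$ of $A_L$ with $\ip sy\neq0$. For elliptic $x$ we have $x^{-1}y(\varpi)x\in H$, so each $\ell$ in \eqref{eq-form} is an eigenvector for $\sigma(y(\varpi))$. This operator is a nonzero multiple of $1-\zeta\ip sy\log q$. Hence $\ell$ kills $\zeta\sigma$, and $\lambda(v)=\lambda(\pr(\zeta v))=0$ for all $v$.
\end{proof}

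\section{Galois and linear periods: Consequences and a counterexample}\label{sec-ex}

Let $E/F$ be a quadratic extension.

\subsection{The Galois case}
Let $\mathbf H$ be any connected reductive $F$-group, $G=\mathbf H(E)$ and $H=\mathbf H(F)$. For an $F$-Levi subgroup $\mathbf M$ of $\mathbf H$, the group $\mathbf M(E)$ is $\theta$-elliptic exactly when $Z_{\mathbf M}/Z_{\mathbf H}$ has the same split rank over $E$ as over $F$.

\begin{cor}\label{cor-gal}
Every RDS of $\mathbf H(F)\backslash\mathbf H(E)$ is a summand of some $\pi=\iota_{\mathbf P(E)}^G\tau$. Here $\mathbf P=\mathbf{MN}$ is an $F$-parabolic subgroup of $\mathbf H$, the group $\mathbf M(E)$ is $\theta$-elliptic, and $\tau$ is a discrete series of $\mathbf M(E)$ with $\mu^G(\tau)\neq0$. For all such data, integration over $\mathbf P(F)\backslash\mathbf H(F)$ gives an isomorphism
\[
\Hom_{\mathbf M(F)}(\tau,1)\cong\Hom^{(2)}_H(\pi,1).
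\]
\end{cor}

\begin{proof}
As $\fr s\cong\fr h$ as $H$-modules, $\Delta=0$ and $\delta_{\mathbf P(E)}^{1/2}=\delta_{\mathbf P(F)}$ on $\mathbf P(F)$. The $\theta$-stable parabolic subgroups are those defined over $F$. Two of them that are conjugate in $G$ are conjugate in $H$. So there is at most one elliptic double coset, and Theorem \ref{thm-class} applies.
\end{proof}

\subsection{Inner forms of general linear groups}
Let $D$ be a central division algebra over $F$. Consider one of the following algebras $\mc B$, with the automorphism $\theta$ of order two that has the indicated fixed algebra.
\begin{enumerate}
\item Linear: $\mc B=M_2(D)$ and $\mc B^\theta=D\times D$.
\item Twisted linear: $\mc B$ is $D$ or $M_2(D)$, according as $D$ has even or odd degree, and $\mc B^\theta$ is the centralizer of $E\subset\mc B$. This is a division algebra.
\item Galois: $\mc B=D\otimes_FE$ and $\mc B^\theta=D$.
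\end{enumerate}
Put $G_n=\GL_n(\mc B)$ and $H_n=\GL_n(\mc B^\theta)$.

\begin{cor}\label{cor-gl}
The RDS of $H_n\backslash G_n$ are exactly the products $\tau_1\times\dots\times\tau_k$, where $n=n_1+\dots+n_k$ and the $\tau_i$ are pairwise inequivalent $H_{n_i}$-distinguished discrete series of $G_{n_i}$. The multiplicity of such a product is $\prod_i\dim\Hom_{H_{n_i}}(\tau_i,1)$.
\end{cor}

\begin{proof}
A cocharacter $y$ of $H_n$ is $H_n$-conjugate to a diagonal one. In cases (2) and (3), each $\fr g^y_j$ is then a sum of copies of $\mc B$, on which $\theta$ has trace zero. So $\Delta(y)=0$. In case (1), $y$ has $2n$ exponents $y_i$, each with a sign $e_i$ recording the factor of $H_n$, and $\sum e_i=0$. Hence
\[
\Delta(y)=\dim D\sum_{y_i>y_j}e_ie_j(y_i-y_j)=-\dim D\int_{\mathbb R}\Bigl(\sum_{y_i>u}e_i\Bigr)^2du\le0 .
\]
Equality holds only if every exponent occurs equally often with the two signs.

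So the space is tempered in all cases. By \eqref{eq-nu}, the only elliptic double cosets that contribute come from $H_n$-conjugates of the standard block triangular subgroups $Q$, with $L=\prod G_{n_i}$. These $L$ are $\theta$-elliptic, and distinct standard $Q$ are not $G_n$-conjugate. There is a unit $u\in\mc B$ with $\theta u=-u$. It normalizes $\mc B^\theta$, and $\fr u\cap\fr s=(\fr u\cap\fr h)u$. Thus $\delta_{Q\cap H}=\delta_Q^{1/2}$ on $Q\cap H$, and $\mc E(Q,\bigotimes\tau_i)\cong\bigotimes\Hom_{H_{n_i}}(\tau_i,1)$.

Finally, $\iota_Q^G\tau$ is irreducible \cite{DKV}. By (H2), $\mu^G(\tau)\neq0$ if and only if $W(\tau)=1$, that is, if and only if the $\tau_i$ are pairwise inequivalent.
\end{proof}

\subsection{Non-tempered spaces}
Here is an example of Theorem \ref{thm-constr} in which $\nu$ can be nonzero and singular. Let $G=\GL_{2n+m}(F)$ and $H=\GL_{n+m}(F)\times\GL_n(F)$. Let $\tau_i$ be pairwise inequivalent discrete series of $\GL_{2n_i}(F)$ with Shalika models, where $\sum n_i=n$. We claim that $\mathbf 1_{\GL_m}\times\tau_1\times\dots\times\tau_k$ is a RDS.

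Take for $Q$ the stabilizer of a flag whose graded pieces are $\lceil m/2\rceil$ lines of signature $(1,0)$, then blocks of signature $(n_i,n_i)$, then $\lfloor m/2\rfloor$ lines of signature $(1,0)$. The character $\delta_{Q\cap H}\delta_Q^{-1/2}$ is $|\cdot|^{(m+1-2j)/2}$ on the $j$th line, and a power of $|\det h_+/\det h_-|$ on each block. Each $\tau_i$ has a nonzero form transforming by the latter character \cite[Proposition 3.1]{FJ}. The resulting data satisfy \eqref{eq-good}. Their Langlands quotient is the stated product, since that product is irreducible \cite{Be}.

\begin{prop}\label{prop-counter}
There is a symmetric space for the split group $\mathbf{SO}_5(F)$ with a tempered RDS that is not a quotient of $\iota_Q^G\tau_\nu$ for any $\theta$-stable $Q$, discrete series $\tau$ and dominant $\nu$.
\end{prop}

\begin{proof}
Let $G$ be the special orthogonal group of $\mathbb H\perp E\perp Fv_0$. Here $\mathbb H$ is a hyperbolic plane containing an isotropic vector $e_1$, the space $E$ carries the norm form, and the form takes the value $-1$ at $v_0$. Let $\theta$ be conjugation by the reflection in $v_0$. Let $Q$ be the stabilizer of the isotropic plane with basis $e_1$, $1_E+v_0$, so that $L\cong\GL_2(F)$.

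The space $v_0^\perp$ has Witt index one, so every isotropic plane meets it in a line. By Witt's theorem, such a plane is $H$-conjugate to the span of $e_1$ and $u+v_0$, with $u\in E$ of norm one. Hence $G=QH$. The group $Q\cap H$ acts on our plane by matrices $\left(\begin{smallmatrix}t&*\\0&\pm1\end{smallmatrix}\right)$, and its identity component is $F^\times\ltimes E$. We have $\delta_{Q\cap H}=|t|^2$ and $\delta_Q^{1/2}=|t|$. The Steinberg representation $\mathrm{St}$ of $\GL_2(F)$ has a nonzero form on which the upper triangular matrices with diagonal $(t_1,t_2)$ act by $|t_1/t_2|$. So \eqref{eq-form} gives a nonzero invariant form $\lambda$ on $\pi=\iota_Q^G\mathrm{St}$.

The symmetric space has rank one, so each $S^-$ is generated by one element $b=z(\varpi)$. Elements of $\fr s$ have matrix rank at most $2$, while nonzero elements of the centre of $\fr l$ have rank $4$. Thus no $\gamma$ is central. By Lemma \ref{lem-geom}(1), all eigenvalues of $\pi_N(b)$ have modulus less than $1$. By \eqref{eq-ct}, \eqref{eq-cartan} and Lemma \ref{lem-vol}, $\lambda$ is square integrable. So a summand $\pi'$ of $\pi$ is a RDS.

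If $\pi'$ is a quotient of $\iota_{Q'}^G\tau_\nu$ with $\nu$ dominant, then $Q'$ is the stabilizer of an isotropic plane, by (H3). An isotropic subspace stable under the reflection lies in $v_0^\perp$, and so is not a plane. Hence $Q'$ is not $\theta$-stable.
\end{proof}

The spectra of such hyperboloids are studied by other means in \cite{GG}.

\section{The support of a square integrable form}\label{sec-supp}

\begin{prop}\label{prop-supp}
Suppose that $H\backslash G$ is tempered. Let $\sigma$ be a representation of $L$ of finite length on which $Z_G$ acts by a unitary character. Suppose that the eigenvalues of $\sigma(y(\varpi))$ have modulus at most $1$ for all dominant cocharacters $y$ of $A_L$. Then $\Hom^{(2)}_H(\iota_Q^G\sigma,1)\subset\mc E(Q,\sigma)$.
\end{prop}

\begin{proof}
Let $\lambda$ be a square integrable form on $\pi=\iota_Q^G\sigma$. Every double coset in $\supp\lambda$ lies in the closure of one that is open in $\supp\lambda$. As elliptic double cosets are closed, it suffices to show that these open ones are elliptic. After conjugating $Q$, we may assume that $QH$ is open in $\supp\lambda$ and that $L$ contains a $\theta$-stable maximal split torus $A$. On sections that vanish on $\supp\lambda\setminus QH$, the form $\lambda$ is given by \eqref{eq-form} with $x=1$ and $\ell\neq0$.

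Let $y$ be a strictly dominant cocharacter of $A_L$. We must show that $z=\theta y-y$ is zero. Put $a=y(\varpi)$ and $b=z(\varpi)$, and note that $b^n\in Ha^{-2n}$.

\emph{Test vectors.} Choose $v$ with $\ell(v)\neq0$ and a compact open subgroup $C\subset Q$ fixing $v$. The set $CH$ is open in $QH$. So there is a $K$ adapted to $A$ with
\[
K\cap Q\subset C,\qquad K\cap QH\subset CH,\qquad QK\cap\supp\lambda\subset QH .
\]
Let $f$ be the $K$-fixed section supported on $QK$ with $f(1)=v$. Put $f_n=\pi(a^{-2n})f$ and $K_n=a^{-2n}Ka^{2n}$ for $n\geq1$. Then $f_n$ is $K_n$-fixed and supported on $Q(K_n\cap\bar U)$, where $K_n\cap\bar U\subset K$. Its value at $1$ is the $C$-fixed vector $v_n=\delta_Q(a)^{-n}\sigma(a)^{-2n}v$.

Suppose that $h\in H$ lies in $Q\bar u$ with $\bar u\in K_n\cap\bar U$. Then $\bar u=ch'$ with $c\in C$ and $h'\in H$. Hence $h\in(Q\cap H)h'$ and $f_n(h')=v_n$. It follows that $\ell(f_n(h))$ is always a nonnegative multiple of $\ell(v_n)$. There is no cancellation in \eqref{eq-form}, and so
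\begin{equation}\label{eq-lower}
|\lambda(\pi(b^n)f)|=|\lambda(f_n)|\ \geq\ |\ell(v_n)|\,\frac{\vol(K_n\cap H)}{\vol(K_n\cap H\cap Q)} .
\end{equation}

\emph{Volumes.} Let $\fr g_{ij}=\fr g_i^y\cap\fr g_j^{\theta y}$ and $g_{ij}=\dim\fr g_{ij}$. Then $g_{ij}=g_{ji}=g_{-i,-j}$. For $i\le j$, put $\fr h_{ij}=\fr h\cap(\fr g_{ij}+\fr g_{ji})$, so that $\fr h\cap\fr q$ is the sum of the $\fr h_{ij}$ with $i\geq0$. On the union of the conjugates of $\log K$, the exponential map is injective and $\theta$-equivariant. It preserves volumes for $H$ and for $H\cap Q$, since its Jacobian depends only on adjoint eigenvalues. We have
\[
\log(K_n\cap H)=\bigoplus_{i\le j}\varpi^{-2ni}(\log K\cap\fr h_{ij}).
\]
So the ratio in \eqref{eq-lower} is a constant times $q^{-2nd_0}$, where $d_0=\sum_{i<0,\,i\le j}|i|\dim\fr h_{ij}$. Also $\delta_Q(a)=q^{-d_1}$ and $\delta_{P(z)}(b)=q^{-2d_2}$, where
\[
d_1=\tfrac14\sum_{i,j}g_{ij}(|i|+|j|),\qquad d_2=\tfrac14\sum_{i,j}g_{ij}|i-j| .
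\]
Now $\max(0,i,j)+\max(0,-i,-j)=\frac12(|i|+|j|+|i-j|)$. Therefore
\[
2d_0=\sum_{i,j}g_{ij}\max(0,-i,-j)+\sum_{i<0}|i|\tr(\theta\,|\,\fr g_{ii})=d_1+d_2+\tfrac12\Delta(y+\theta y).
\]
The element $b$ lies in $S^-$ for some chamber. By Lemma \ref{lem-vol} and \eqref{eq-lower},
\begin{equation}\label{eq-mass}
|\lambda(\pi(b^n)f)|^2\,\vol_X(b^nK)\ \gg\ q^{-n\Delta(y+\theta y)}\,|\ell(\sigma(a)^{-2n}v)|^2 .
\end{equation}

The sequence $\ell(\sigma(a)^{-2n}v)$ is a nonzero exponential polynomial whose bases have modulus at least $1$. As $\Delta\le0$, the right side of \eqref{eq-mass} does not tend to zero. If $z\ne0$, the sets $b^nK$ leave every compact subset of $X$, so the left side does tend to zero. Hence $z=0$.
\end{proof}

\section{Square integrability of closed orbit forms}\label{sec-sq}

\begin{prop}\label{prop-sq}
Let $L$ be $\theta$-elliptic and $\tau$ a discrete series of $L$, and assume \eqref{eq-good}. Then every form $\lambda$ on $\pi=\pi_\nu$ given by \eqref{eq-form} with $x=1$ is square integrable.
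\end{prop}

The proof takes up this section. We assume that $\lambda\neq0$, so that $\nu$ is rational, and that $X$ is not compact. Put $\Phi(v)(g)=\lambda(\pi(g)v)$.

\subsection{Asymptotics}

\begin{lem}\label{lem-asymp}
Let $(S,P_0)$ be a chamber and $b=z(\varpi)\in S^-$. There is a form $\lambda_z=\sum_\gamma\xi_\gamma\circ j_\gamma$ on $V$, with $\xi_\gamma$ a linear form on $\sigma_\gamma$, that has the following properties.
\begin{enumerate}
\item Each $\gamma$ in the sum is central, and $\ip\kappa{z_\gamma}\geq0$ for all dominant $\kappa\in\fr a_L$.
\item For each $v\in V$ there are $d$ and $r<1$ such that, for all $a\in S^-$ and $n\geq0$,
\begin{align*}
|\lambda(\pi(a)v)|&\ll\delta_{P_0}(a)^{1/2}(1+\|a\|)^d,\\
|(\lambda-\lambda_z)(\pi(b^na)v)|&\ll r^n\,\delta_{P_0}(b^na)^{1/2}(1+\|a\|)^d .
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=P(z)$. We first bound the support of $r_P\lambda$. Let $Q'=L'U'$ be a maximal parabolic subgroup containing $Q$. It is $\theta$-stable, because $L$ is $\theta$-elliptic. Let $e$ span the line $\bigwedge^{\dim U'}\fr u'$ in $\mc W=\bigwedge^{\dim U'}\fr g$, and let $\kappa$ be the character of $Q$ on this line. As $Q'$ varies, these $\kappa$ span the dominant cone.

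Put $e_g=g^{-1}e$, and grade $\mc W=\bigoplus\mc W_j$ by $z$. The set $\mc C_\kappa=\{Qg:e_g\in\mc W_{\geq0}\}$ is closed and $P$-stable. It contains $\gamma$ if and only if $\ip\kappa{z_\gamma}\ge0$.

The involution $\theta$ exchanges $\mc W_j$ and $\mc W_{-j}$. Choose a $\theta$-invariant norm on $\mc W$ that is the maximum of the norms of the components. For $h\in H$ we have $\theta e_h=\pm e_h$, so the projection of $e_h$ to $\mc W_{\geq0}$ has norm $\|e_h\|$. Since $b^{-n}$ acts on $\mc W_j$ by $\varpi^{-nj}$,
\[
\|(e_g)_{<0}\|\le q^{-n}\|e_g\|\qquad\text{for }g\in QHb^n .
\]
If $v$ vanishes on $\mc C_\kappa$, then $\|(e_g)_{<0}\|/\|e_g\|$ has a positive lower bound on the compact support of $v$. So $\pi(b^n)v$ vanishes on $QH$ for large $n$, and $r_P\lambda(\bar v)=0$. By a partition of unity, $r_P\lambda$ factors through $V[\mc C]_N$, where $\mc C=\bigcap_\kappa\mc C_\kappa$.

For $\gamma$ in $\mc C$ we have $\ip\nu{z_\gamma}\geq0$. By Lemma \ref{lem-geom}(1), the eigenvalues of $b$ on $V[\mc C]_N$ have modulus at most $1$, and only central $\gamma$ attain $1$. Let $\lambda_z$ be $r_P\lambda$ composed with the projection onto the part of modulus $1$. Lemma \ref{lem-geom}(2) gives the expansion of $\lambda_z$ and (1).

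Let $K$ be adapted to $S$ and fix $v$. Let $\mc Z$ be the span of the forms $\lambda T_a$ on $V^K$. By \eqref{eq-Ta}, \eqref{eq-ct} and the last paragraph, $T_b$ has spectral radius at most $1$ on $\mc Z$. This holds for each generator of $S^-$, so $T_a$ has norm $\ll(1+\|a\|)^d$ on $\mc Z$. The first estimate follows. Now write $\lambda=\lambda'+\lambda''$ in $\mc Z$, according to the eigenvalues of $T_b$ of modulus $1$ and of modulus less than $1$. Comparing exponential polynomials in $n$ in \eqref{eq-ct}, applied to $\pi(a)v$, gives
\[
\lambda_z(\pi(b^na)v)=\delta_{P_0}(b^na)^{1/2}\lambda'(T_b^nT_av).
\]
The error is $\delta_{P_0}(b^na)^{1/2}\lambda''(T_b^nT_av)$, which gives the second estimate.
\end{proof}

\subsection{Height functions}
We truncate $X$ by polytopes, in the manner of Arthur. Let $\alpha$ run over the simple relative roots of $G$, and let $P_\alpha=M_\alpha N_\alpha$ be a maximal parabolic subgroup of type $\alpha$. Let $r_\alpha$ be the subrepresentation of $\bigwedge^{\dim N_\alpha}\fr g$ generated by the line $\bigwedge^{\dim N_\alpha}\fr n_\alpha$. Its highest weight $\kappa_\alpha$ has multiplicity one. Every other weight is $\kappa_\alpha-\alpha$ minus a possibly empty sum of simple roots. Let $n_\alpha$ be the sum of the coefficients of $\kappa_\alpha$ on the simple roots, and put $\hat\alpha=\kappa_\alpha/n_\alpha$. Using ultrametric operator norms, define
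\[
t_\alpha(g)=n_\alpha^{-1}\log\|r_\alpha(g^{-1}\theta(g))\|,\qquad t=\max_\alpha t_\alpha .
\]
These are functions on $X$, invariant under a compact open subgroup. The differences $t_\alpha(xg)-t_\alpha(x)$ are bounded for $g$ in a compact set. For a small constant $0<\epsilon<\frac12$, put
\[
X_\alpha(R)=\{x\in X:\ t_\alpha(x)\geq R,\ \ t(x)\le(1+\epsilon)R\}.
\]

\begin{lem}\label{lem-height}
Let $(S,P_0)$ be a chamber, and let $a\in S^-$ and $\omega\in\Omega$.
\begin{enumerate}
\item The function $t$ is bounded below, and $t(a\omega)\asymp\|a\|$ for large $\|a\|$.
\item To each $\alpha$ that is nontrivial on $S$ one can attach an element $1\neq b=z(\varpi)\in S^-$, a positive multiple $\eta$ of $z$, and a smooth function $t^0$ on $G$ with
\[
t^0(pg)=t^0(g)-\log\chi_\eta(p)\qquad(p\in P(z)),
\]
so that the following holds. Let $\Gamma\subset G$ be compact, let $R$ be large, and suppose that $a\omega\in X_\alpha(R)$. Then $\alpha$ is nontrivial on $S$, we have $a\in b^nS^-$ with $n\gg R$, and $t_\alpha=t^0$ on $a\omega\Gamma$.
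\end{enumerate}
\end{lem}

\begin{proof}
Realize the simple roots using a $\theta$-stable maximal split torus $A\supset S$ \cite{HW} and a minimal parabolic subgroup of $P_0$ containing $A$. Define a dominant vector $u$ by $\ip\beta u=-2\log|\beta(a)|$ for all roots $\beta$. Since $a^{-1}\theta(a)=a^{-2}$, we have $t_\beta(a\omega)=\ip{\hat\beta}u+O(1)$ for simple $\beta$. This gives (1).

Write $\alpha=\sum_\beta m_\beta\hat\beta$. Distinct simple roots have nonpositive inner product, so $m_\beta\le0$ for $\beta\neq\alpha$. Summing coefficients on the simple roots gives $\sum m_\beta=1$. Hence, for $a\omega\in X_\alpha(R)$,
\begin{equation}\label{eq-deep}
\ip\alpha u\geq R\,(1-\epsilon(m_\alpha-1))-O(1)\geq R/2,
\end{equation}
provided that $\epsilon$ was chosen small enough in terms of the root system. In particular, $\alpha$ is nontrivial on $S$.

For any $\alpha$ nontrivial on $S$, both $P_\alpha$ and $\theta\bar P_\alpha$ contain $P_0$. So $\hat\alpha$ and $-\theta\hat\alpha$ are dominant. Put $\eta=\hat\alpha-\theta\hat\alpha$, and let $z$ be a cocharacter of $S$ that is a positive multiple of $\eta$. Then $P(z)=P_\alpha\cap\theta\bar P_\alpha$. If $\beta$ is a root in its unipotent radical, then $\beta$ or $-\theta\beta$ occurs in $N_\alpha$. As $\theta u=-u$, this gives $\ip\beta u\geq\ip\alpha u$. By \eqref{eq-deep}, $a\in b^nS^-$ with $n\gg R$.

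Let $\pr_\alpha$ be the $A$-equivariant projection onto the highest weight line of $r_\alpha$, and put
\[
t^0(g)=n_\alpha^{-1}\log\|r_\alpha(g)^{-1}\pr_\alpha r_\alpha(\theta g)\| .
\]
For $p\in P(z)$ we have $p\in P_\alpha$ and $\theta p\in\bar P_\alpha$, which gives the transformation law. By \eqref{eq-deep}, $\kappa_\alpha(a)^2r_\alpha(a^{-2})=\pr_\alpha+O(e^{-R/2})$. The ultrametric inequality now gives $t_\alpha=t^0$ on $a\omega\Gamma$ for large $R$.
\end{proof}

Apply Lemma \ref{lem-asymp} to the finitely many $z$ that Lemma \ref{lem-height} attaches to the chambers in \eqref{eq-cartan}. For each $\gamma$ that occurs in some $\lambda_z$, let $s_\gamma\in\fr a_L$ be the conjugate of $\eta$ by $\gamma$. It is a positive multiple of $z_\gamma\neq0$. Let $\Sigma$ be the finite set of all the $s_\gamma$.

Choose a strictly dominant cocharacter $y$ of $A_L$, and put $c(s)=\ip sy\log q$. As $y$ lies in the interior of the dominant cone, Lemma \ref{lem-asymp}(1) gives
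\begin{equation}\label{eq-pos}
c(s)>0\qquad\text{for all }s\in\Sigma .
\end{equation}
Let $\mc P$ be the finite set of representations $\iota_{Q'}^G\tau_{\pm\nu}$, where $Q'$ has Levi factor $L$. We take $y$ generic, so that $c$ is injective on the finite set formed by $W(L)\Sigma$, by $\nu$, and by the real exponents of $A_L$ in $\Pi_{\bar U}$ for $\Pi\in\mc P$.

\subsection{A Hecke operator}
Fix $K\subset K_0$ adapted to $A_L$. Take it so small that $\tau^{K\cap L}\neq0$, that all the $t_\alpha$ and $t^0$ are right $K$-invariant, and that every irreducible subquotient of $\pi_{\pm\nu}$ has a nonzero $K$-fixed vector. Let $\mc H$ be the Hecke algebra of $(G,K)$, with its usual involution $*$. It acts on functions on $G/K$ by right translation. By the last condition on $K$, passing to $K$-fixed vectors preserves the submodule lattices of $\pi_{\pm\nu}$ and the homomorphisms between them.

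Let $f\in V^K$ be a nonzero section supported on $QK$. Put $a_0=y(\varpi)$ and
\[
T=\delta_Q(a_0)^{-1/2}\tau_\nu(a_0)\,e_Ka_0^{-1}e_K\in\mc H,
\]
where $\tau_\nu(a_0)$ is a scalar. The section $\pi_s(a_0^{-n})f$ is supported on $Qa_0^{-n}(K\cap\bar U)a_0^n$. On $a_0^{-n}(K\cap\bar U)a_0^n$ it has the constant value $(\delta_Q^{1/2}\tau_s)(a_0)^{-n}f(1)$. Averaging over $K$ for $n=1$ gives
\begin{equation}\label{eq-eig}
\pi_{\nu+s}(T)f=e^{c(s)}f .
\end{equation}
Moreover, \emph{$f$ generates $\pi$}. Indeed, suppose that a section $\tilde f$ of the contragredient is orthogonal to all translates of $f$. Letting $n\to\infty$ gives $\ip{f(1)}{\tilde f(g)}=0$ for all $g$. Since $\tau$ is irreducible, $\tilde f=0$.

\begin{lem}\label{lem-phi}
There is $\phi\in\mc H$ such that $\phi$ and $\phi^*$ annihilate every $\Pi\in\mc P$, and such that the operators
\[
D_s=\frac d{d\zeta}\Big|_{\zeta=0}\pi_{\nu+\zeta s}(\phi),\qquad D'_s=\frac d{d\zeta}\Big|_{\zeta=0}\pi_{-\nu+\zeta s}(\phi)\qquad(s\in\fr a_L)
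\]
on $V^K$ satisfy $D_sf=c(s)f$.
\end{lem}

\begin{proof}
We claim that $T$ is semisimple on its generalized $1$-eigenspace in $\Pi^K$, for each $\Pi=\iota_{Q'}^G\tau_{\pm\nu}$. The kernel of $\Pi^K\to\Pi_{\bar U}$ is killed by a power of $T$, and this map carries $T$ to $\tau_\nu(a_0)\Pi_{\bar U}(a_0)^{-1}$ \cite[\S4.1]{Ca}. By the choice of $y$, it suffices to show that $a_0$ is semisimple on the part of $\Pi_{\bar U}$ with real exponent $\nu$.

This part comes from the part with real exponent $\nu$ of the Jacquet module along $\bar Q_\nu=P(z)$, where $z$ is a positive multiple of $-\nu$. There the eigenvalues of $z(\varpi)$ have modulus $q^{\|\nu\|\|z\|}$. By Lemma \ref{lem-geom}(1) and the Cauchy--Schwarz inequality, only a $\gamma$ with $z_\gamma=\pm z$ contributes, the sign being that in the definition of $\Pi$. There is at most one such double coset. Up to conjugation and a twist, its $\sigma_\gamma$ is $\rho=\iota_{Q\cap L_\nu}^{L_\nu}\tau$. The claim now follows from Lemma \ref{lem-geom}(2), applied in the group $L_\nu$ with exponent $0$ and $r=1$.

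So there is a polynomial $m$ with $m(1)=0$ and $m'(1)=1$ such that $\phi=m(T)$ annihilates all $\Pi\in\mc P$. The set $\mc P$ is closed under Hermitian duals, so $\phi^*$ annihilates them too. Finally, \eqref{eq-eig} gives $D_sf=c(s)f$.
\end{proof}

\begin{lem}\label{lem-model}
Let $z$, $\eta$, $t^0$ be as in Lemma \ref{lem-height}, and let $\gamma$ occur in $\lambda_z$. For $v\in V^K$, put $\Psi_\gamma(v)(g)=\xi_\gamma(j_\gamma(\pi(g)v))$. Regard $t^0$ as a multiplication operator, and let $s=s_\gamma$. Then
\[
[t^0,\phi]\,\Psi_\gamma(v)=\Psi_\gamma(D_sv),\qquad[\phi^*,t^0]\,\Psi_\gamma(v)=\Psi_\gamma\bigl((D'_s)^*v\bigr).
\]
\end{lem}

\begin{proof}
For small $\zeta$, the function $u_\zeta=J_\gamma(\nu+\zeta s)v$ on $G$ lies in $\iota_P^G(\sigma_\gamma\otimes\chi_{\zeta\eta})$. It is holomorphic in $\zeta$, and $\Psi_\gamma(v)=\xi_\gamma\circ u_0$. The function $e^{\zeta t^0}u_\zeta$ lies in $\iota_P^G\sigma_\gamma$, which is isomorphic to a member of $\mc P$. So $\phi(e^{\zeta t^0}u_\zeta)=0$. Also $\phi u_\zeta=J_\gamma(\nu+\zeta s)\pi_{\nu+\zeta s}(\phi)v$ and $\pi_\nu(\phi)=0$. Differentiating at $\zeta=0$ gives
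\[
-\phi(t^0u_0)=J_\gamma(\nu)D_sv .
\]
As $\phi u_0=0$, the first identity follows. For the second, replace $\phi$ by $\phi^*$, and use $\pi_{\nu+\zeta s}(\phi^*)=\pi_{-\nu-\zeta s}(\phi)^*$ for real $\zeta$.
\end{proof}

\subsection{A positivity lemma}

\begin{lem}\label{lem-pos}
Let $B_{s's}\in\End(V^K)$ for $s,s'\in\Sigma$. Suppose that $\sum_{s,s'}(B_{s's}v_s,v_{s'})\geq0$ for all families $(v_s)$ in $V^K$, and that
\begin{enumerate}
\item[(i)] $B_{s's}\pi_\nu(\phi')=\pi_{-\nu}(\phi')B_{s's}$ for all $\phi'\in\mc H$;
\item[(ii)] $B_{s's}D_s=D'_{s'}B_{s's}$;
\item[(iii)] $\sum_{s,s'}B_{s's}D_s=0$.
\end{enumerate}
Then all the $B_{s's}$ are zero.
\end{lem}

\begin{proof}
We have $\pi_{\pm\nu}=\iota_{Q_\nu}^G(\rho\otimes\chi_{\pm\nu})$, so the $*$-algebra $\mc A=\End_{L_\nu}(\rho)$ acts on $V$ and commutes with $\pi_{\pm\nu}$. By (H2) for $L_\nu$, it has a basis of unitaries $\mc R_w$, indexed by the $w\in W(\tau)$ that fix $\nu$. Let $\tr C$ denote the coefficient of $\mc R_1$ in $C\in\mc A$. Then $\tr(C^*C)>0$ for $C\ne0$.

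\emph{Step 1: the maps $\pi_\nu\to\pi_{-\nu}$.} By (i), we may assume that $\Hom_G(\pi_\nu,\pi_{-\nu})\neq0$. We claim that there are $w_0\in W(L)$ and intertwining operators $J(s):\pi_{\nu+s}\to\pi_{-\nu+w_0s}$, holomorphic near $0$, such that $J=J(0)$ has two properties:
\begin{itemize}
\item $C\mapsto JC$ is a bijection from $\mc A$ onto $\Hom_G(\pi_\nu,\pi_{-\nu})$;
\item $CJ=JC'$ for a $*$-automorphism $C\mapsto C'$ of $\mc A$.
\end{itemize}
If $\nu=0$, take $J(s)=1$. In general, let $z$ be a cocharacter that is a positive multiple of $\nu$, so that $P(z)=Q_\nu$. By Lemma \ref{lem-geom}, the part of the Jacquet module of $\pi_\nu$ with real exponent $-\nu$ is $\sigma_\gamma=\rho^\gamma\otimes\chi_{-\nu}$, for the unique $\gamma$ with $z_\gamma=-z$. By Frobenius reciprocity, each map $\pi_\nu\to\pi_{-\nu}$ is $\iota_{Q_\nu}^G(A)J_\gamma(\nu)$ for a unique $A\in\Hom_{L_\nu}(\rho^\gamma,\rho)$.

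As this space is nonzero, (H3) for $L_\nu$ lets us choose $\gamma$ to normalize $L$ and fix $\tau$. Let $w_0$ be the class of $\gamma^{-1}$. The normalized intertwining operators of $L_\nu$ give a holomorphic family $A(s)$ with $A(0):\rho^\gamma\to\rho$ unitary. Put $J(s)=\iota_{Q_\nu}^G(A(s))J_\gamma(\nu+s)$. The operator $J_\gamma(\nu)$ is given by an integral over the unipotent radical of $\bar Q_\nu$, so it commutes with $\mc A$. The claim follows, with $C'=A(0)^{-1}CA(0)$.

\emph{Step 2: positivity.} By (H3), $V^K=\bigoplus I_i^K\otimes\C^{n_i}$ and $\mc A=\bigoplus M_{n_i}(\C)$. The quotient of an $\mc H$-module by the radical of a positive semidefinite invariant form is semisimple. So $I_i^K$ carries at most one nonzero such form $\beta_i$, up to scalars. Put $\beta_i=0$ if there is none. The simple quotients of the $I_i^K$ are inequivalent. Hence every positive semidefinite invariant form on $(V^K)^\Sigma$ is $\sum\beta_i\otimes\beta_i'$, with $\beta_i'$ positive semidefinite on $(\C^{n_i})^\Sigma$.

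Tensor each $\beta_i$ with the standard form on $\C^{n_i}$, and write the sum as $(JC_0\,\cdot,\cdot)$ with $C_0\in\mc A$. The adjoint of $C\in\mc A$ for this form is $C^*$. So $C'C_0=C_0C$ for all $C$, and hence $C_0^*C_0$ is central. After rescaling the $\beta_i$, it is the central idempotent $e$ supported on the $i$ with $\beta_i\neq0$. Therefore
\[
B_{s's}=JC_{s's},\qquad C_{s's}=C_0Y_{s's},
\]
where $Y=(Y_{s's})$ is a positive semidefinite matrix over $e\mc A$. The matrix $\mathbf C=(C_{s's})$ satisfies $\mathbf C^*\mathbf C=Y^2$.

\emph{Step 3: cross terms.} The operator $J(\zeta ws)\mc R_w(\zeta s)$ intertwines $\pi_{\nu+\zeta s}(\phi)$ with $\pi_{-\nu+\zeta w_0ws}(\phi)$. Differentiating gives $J\mc R_wD_s=D'_{w_0ws}J\mc R_w$ for all $s\in\fr a_L$. Write $C_{s's}=\sum_wx_w\mc R_w$ and apply (ii) to $f$. We get
\[
\sum_wx_w\bigl(c(s)-c((w_0w)^{-1}s')\bigr)J\mc R_wf=0 .
\]
Since $f$ generates $\pi$ and $c$ is injective on $W(L)\Sigma$, we have $x_w=0$ unless $w_0ws=s'$. Hence the $(s',s)$ entry of $Y^2=\mathbf C^*\mathbf C$ lies in the span of the $\mc R_w$ with $ws=s'$. Matrices with this property form an algebra, and $Y$ is a polynomial in $Y^2$. So $Y$ has the property too, and $\tr Y_{s's}=0$ for $s\ne s'$.

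Finally, apply (iii) to $f$. It gives $C_0\sum_{s,s'}c(s)Y_{s's}=0$. Multiplying by $C_0^*$ and applying $\tr$, we obtain $\sum_sc(s)\tr Y_{ss}=0$. By \eqref{eq-pos}, every $Y_{ss}$ is zero. Hence $Y=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-sq}}
Fix a basis $v_i=\pi(\phi_i)f$ of $V^K$, with $\phi_i\in\mc H$, and put
\[
\mc M(R)=\sum_i\int_{t\le R}|\Phi(v_i)|^2\,dx .
\]
Since $V^K$ generates $\pi$, it suffices to show that $\mc M$ is bounded. By \eqref{eq-cartan} and Lemma \ref{lem-height}(1), the number of $K$-orbits in $\{t\le R\}$ grows polynomially. By Lemmas \ref{lem-vol} and \ref{lem-asymp}(2), so does $\mc M(R)$. Suppose that $\mc M(R)=O(R^k)$ for some $k>0$. We will show that
\begin{equation}\label{eq-shell}
\mc M\bigl((1+\tfrac{2\epsilon}3)R\bigr)-\mc M\bigl((1+\tfrac\epsilon3)R\bigr)=O(R^{k-1}).
\end{equation}
Sum this over a geometric progression of values of $R$. It gives $\mc M(R)=O(R^{k-1})$ if $k>1$, and $\mc M(R)=O(1)$ if $k<1$. Starting from $k\in\frac12+\mathbb Z$, the proposition follows in finitely many steps.

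\emph{Step 1: separating the directions.} Put $\Theta_\alpha=[t_\alpha,\phi]$, so that $\Theta_\alpha^*=[\phi^*,t_\alpha]$. These operators and the elements of $\mc H$ are \emph{local}: they send a function $u$ to $x\mapsto\int_\Gamma A(x,g)u(xg)\,dg$, with $\Gamma$ compact and $A$ bounded. For $s\in\Sigma$, choose a polynomial $m_s$ that is $1$ at $c(s)$ and $0$ at the other points of $c(\Sigma)$. Define linear maps $\Phi_{\alpha,s}$ on $V^K$ by
\[
\Phi_{\alpha,s}(v_i)=\phi_i\,m_s(\Theta_\alpha)\,\Phi(f).
\]
By locality, $\int_{t\le2R}|\Phi_{\alpha,s}(v)|^2\,dx=O(R^k)$.

Write $u\approx u'$ if the $L^2$-norm of $u-u'$ on $X_\alpha(R)$ decays exponentially in $R$. We claim that, for fixed $v\in V^K$ and $\phi'\in\mc H$,
\begin{equation}\label{eq-approx}
\begin{aligned}
\Phi(v)&\approx\textstyle\sum_s\Phi_{\alpha,s}(v),&\qquad\phi'\,\Phi_{\alpha,s}(v)&\approx\Phi_{\alpha,s}(\pi(\phi')v),\\
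\Theta_\alpha\Phi_{\alpha,s}(v)&\approx\Phi_{\alpha,s}(D_sv),&\Theta_\alpha^*\Phi_{\alpha,s}(v)&\approx\Phi_{\alpha,s}((D'_s)^*v).
\end{aligned}
\end{equation}
Let $a\omega\in X_\alpha(R)$, and let $\Gamma$ be a large fixed compact set. By Lemmas \ref{lem-asymp} and \ref{lem-height}, on $a\omega\Gamma$ we have
\[
t_\alpha=t^0,\qquad\Phi(v)=\sum_\gamma\Psi_\gamma(v)+O\bigl(\delta_{P_0}(a)^{1/2}e^{-\epsilon'R}\bigr)
\]
for some $\epsilon'>0$. By Lemmas \ref{lem-phi} and \ref{lem-model}, $\Psi_\gamma(f)$ is an eigenfunction of $[t^0,\phi]$ with eigenvalue $c(s_\gamma)$. So near $a\omega$, with an error of the same order, $\Phi_{\alpha,s}(v)=\sum_{s_\gamma=s}\Psi_\gamma(v)$. These sums satisfy the four identities exactly, by Lemma \ref{lem-model}. Summing the squared errors over the $K$-orbits in $X_\alpha(R)$, using Lemma \ref{lem-vol}, proves \eqref{eq-approx}.

\emph{Step 2: the conservation law.} Let $\psi$ be a smooth function on $\mathbb R$ that equals $1$ on $(-\infty,1]$, equals $0$ on $[1+\epsilon,\infty)$, and has negative derivative in between. Put
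\[
\Xi=\prod_\alpha\psi(t_\alpha/R),\qquad\Xi_\alpha=-\psi'(t_\alpha/R)\prod_{\beta\neq\alpha}\psi(t_\beta/R).
\]
Then $\Xi$ has compact support, and $\Xi_\alpha$ is nonnegative and supported in $X_\alpha(R)$. Define $B_{s's}(R)\in\End(V^K)$ by
\[
(B_{s's}(R)v,v')=\sum_\alpha\int_X\Xi_\alpha\,\Phi_{\alpha,s}(v)\,\overline{\Phi_{\alpha,s'}(v')}\,dx .
\]
The matrix $B(R)$ is positive semidefinite. The commutator of $\Xi_\alpha$ with a local operator is local, with a kernel that is $O(R^{-1})$ and supported in $\{t\le2R\}$. So in these integrals we may move $\phi'$ or $\Theta_\alpha$ to the other factor, as its adjoint, at a cost of $O(R^{k-1})$. By \eqref{eq-approx}, $B(R)$ satisfies (i) and (ii) of Lemma \ref{lem-pos} up to $O(R^{k-1})$.

Next, $\phi\Phi(v)=0$ and $\phi^*\Phi(v')=0$. As $\Xi$ has compact support,
\[
\int_X\bigl([\Xi,\phi]\Phi(v)\bigr)\,\overline{\Phi(v')}\,dx=0 .
\]
By Taylor's formula, $R\,[\Xi,\phi]+\sum_\alpha\Xi_\alpha\Theta_\alpha$ is local, with a kernel that is $O(R^{-1})$ and supported in $\{t\le2R\}$. Therefore
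\[
\sum_\alpha\int_X\Xi_\alpha\,\bigl(\Theta_\alpha\Phi(v)\bigr)\,\overline{\Phi(v')}\,dx=O(R^{k-1}).
\]
The proof of \eqref{eq-approx} also gives $\Theta_\alpha\Phi(v)\approx\sum_s\Phi_{\alpha,s}(D_sv)$. So $B(R)$ satisfies (iii) up to $O(R^{k-1})$.

\emph{Step 3: conclusion.} Suppose that $\|B(R)\|/R^{k-1}\to\infty$ along a sequence $R\to\infty$. A limit point of $B(R)/\|B(R)\|$ is then a nonzero positive semidefinite solution of (i)--(iii), contrary to Lemma \ref{lem-pos}. Hence $B(R)=O(R^{k-1})$. The first relation in \eqref{eq-approx} now gives
\[
\int_X\Bigl(\sum_\alpha\Xi_\alpha\Bigr)|\Phi(v_i)|^2\,dx=O(R^{k-1}).
\]
On the set where $(1+\frac\epsilon3)R\le t\le(1+\frac{2\epsilon}3)R$, the function $\sum_\alpha\Xi_\alpha$ is bounded below by a positive constant independent of $R$. This proves \eqref{eq-shell}. \qed

\end{document}
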